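\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\e}{\epsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The onset of discontinuity in optimal transportation]
{Vacuum, curvature, and the onset of discontinuity in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the Ma--Trudinger--Wang condition fails, the optimal map between smooth positive densities on a closed Riemannian manifold can be discontinuous. We determine how such a discontinuity is born. Suppose the densities depend smoothly on a parameter $\tau$, and the density of their Wasserstein midpoint comes down to zero at $\tau=0$, transversally and at one nondegenerate point. We show that a vacuum then opens in the midpoint, asymptotic to an explicit ellipsoid of size $\sqrt\tau$. The optimal map tears along the projection of this ellipsoid, with a semicircular jump profile, and remains smooth elsewhere. The law is the same for all manifolds and all dimensions.

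This scenario is stable under perturbation, and occurs on every manifold having a negative sectional curvature. On hyperbolic surfaces, and more generally on nonfocal ones, it is the way in which a generic path of densities first loses regularity. The proof recasts optimal transportation as an obstacle problem for two membranes, whose blow-up along a null plane of the Kim--McCann metric is solved by plane waves.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, let $c=d^2/2$, and let $f$ and $\bar f$ be smooth positive probability densities on $M$. Among the Borel maps $F$ pushing $f$ forward to $\bar f$, exactly one minimizes
\[
\int_M c(x,F(x))\,f(x)\,d\mathrm{vol}(x),
\]
and it takes the form $F=\exp\nabla u$ for a semiconvex potential $u$ \cite{McCann}. The regularity of $F$ is governed by curvature. Ma, Trudinger \& Wang \cite{MTW} found a fourth order condition on a cost which yields smoothness on suitable Euclidean domains. Loeper \cite{Loeper} showed that its weak form {\bf (A3w)} is necessary for continuity, and Kim \& McCann \cite{KM} identified it with the sign of the curvature of certain null planes in the pseudo-Riemannian metric $-c_{i\bar j}dx^idx^{\bar j}$. On closed manifolds the question of continuity is now settled: {\bf (A3w)} is necessary \cite{Loeper,FRV}, and the preprints \cite{OAI1,OAI2} show that it is sufficient.

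Most manifolds violate {\bf (A3w)}; one negative sectional curvature is enough. For them far less is known. Loeper's discontinuous maps come from a limiting argument, which does not describe their discontinuities. De Philippis \& Figalli \cite{DPF} proved that $F$ is smooth outside a closed null set. The finer descriptions of singular sets due to Figalli \cite{Figalli}, Kitagawa \& McCann \cite{KiM}, Chen, Li, Li, Liu \& Wu \cite{CLLLW} and McCann \& Rakshit \cite{MR} concern the Euclidean cost, where singularities are caused by a nonconvex target and can be traced to its boundary. A singularity caused by curvature has no boundary to come from. Yet $F$ is the identity when $f=\bar f$, so as the densities are pulled apart there is a first moment at which it breaks. To our knowledge, what happens at that moment has not been described in any dimension.

The purpose of this paper is to describe it. The quantity to watch is the density $\rho$ of the mass when it is halfway to its destination. As long as $\rho$ is smooth and positive, $F$ is a diffeomorphism. We study the case in which $\rho$ touches zero at one nondegenerate point, and prove three things.
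\begin{itemize}
\item[(a)] Past this moment an ellipsoidal vacuum opens and $F$ jumps across its projection. We compute the ellipsoid and the jump, and show that there are no other singularities (Theorem \ref{T:tear}).
\item[(b)] In every dimension the scenario is stable, and it occurs whenever $M$ has a negative sectional curvature (Theorem \ref{T:stable}).
\item[(c)] On nonfocal surfaces it is generic: an open dense set of paths of densities either never loses regularity or loses it in this way (Theorem \ref{T:generic}).
\end{itemize}
These statements play for optimal maps the role that the formation and development of shocks play for conservation laws.

Several ingredients have precedents. The forward and backward potentials we use are those of Bernard \& Buffoni \cite{BB}. Parameterizing by midpoints is a form of Minty's rotation, which McCann, Pass \& Warren \cite{MPW} applied to general costs, and Mooney \& Savin \cite{MS} combined a similar rotation with a free boundary problem to build singular solutions of the special Lagrangian equation. That equations of Monge--Amp\`ere type can degenerate at interior points goes back to Heinz; see \cite{Schulz}. Ellipses are known to solve anisotropic equilibrium problems \cite{ellipse}, and our decomposition of the model solution into plane waves follows an idea of Carrillo \& Shu \cite{CS}. What is new is the two-membrane problem satisfied by the potentials, its comparison principle, and the barriers which tie the true transportation problem to the model.

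Section \ref{S:frame} sets up the midpoint framework, Section \ref{S:results} states the results, and Section \ref{S:proofs} proves the tearing law and its stability. Section \ref{S:persp} records what remains open. Three appendices contain a regularity criterion for very eccentric sections, the construction of examples, and the genericity argument.

\section{Midpoint framework}\label{S:frame}

A \emph{pair} means two smooth positive probability densities $(f,\bar f)$. A \emph{path} is a smooth family of pairs indexed by a compact interval. Both are given the $C^\infty$ topology.

Each pair has Kantorovich potentials $u,\bar u$, which are $c$-transforms of each other and satisfy $u(x)+\bar u(\bar x)+c(x,\bar x)\ge0$. The optimal plan is carried by the set $\Gamma$ where equality holds, and we write $\partial^cu(x)=\{\bar x\mid(x,\bar x)\in\Gamma\}$. The potentials are unique up to $(u+a,\bar u-a)$ and, once normalized, depend continuously on the pair in the uniform norm \cite{McCann,Villani}. Define
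\begin{equation}\label{phipm}
\phi^+(z)=\min_x\{\tfrac12u(x)+c(x,z)\},\qquad
\phi^-(z)=\max_{\bar x}\{-\tfrac12\bar u(\bar x)-c(z,\bar x)\}.
\end{equation}
We have
\begin{equation}\label{triangle}
c(x,z)+c(z,\bar x)\ge\tfrac12c(x,\bar x),
\end{equation}
with equality exactly when $z$ is a midpoint of $x$ and $\bar x$. Hence $\phi^+\ge\phi^-$, and $Z=\{\phi^+=\phi^-\}$ is the set of midpoints of pairs in $\Gamma$. We call $V=M\setminus Z$ the \emph{vacuum}. Since each $x$ has a partner in $\Gamma$,
\begin{equation}\label{invert}
\tfrac12u(x)=\max_z\{\phi^+(z)-c(x,z)\}.
\end{equation}
Exchanging $f$ with $\bar f$ replaces $\phi^\pm$ by $-\phi^\mp$. We often use this symmetry.

Let $\U\subset TM$ be the open set of $(z,p)$ for which the geodesic $\sigma\in[-1,1]\mapsto\exp_z(\sigma p)$ contains no pair of conjugate points. Let $H(z,p)$ be the Hessian at $z$ of the corresponding smooth branch of $c(\cdot,\exp_zp)$, and let $j(z,p)>0$ be the Jacobian of $\exp_z$ at $p$. If the graph of $\nabla\phi$ lies in $\U$, set
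\begin{align*}
X[\phi]&=\exp(-\nabla\phi),& P[\phi]&=H(z,-\nabla\phi)-\nabla^2\phi,& A[\phi]&=f(X)\,j(z,-\nabla\phi)\det P,\\
\bar X[\phi]&=\exp(\nabla\phi),& \bar P[\phi]&=H(z,\nabla\phi)+\nabla^2\phi,& \bar A[\phi]&=\bar f(\bar X)\,j(z,\nabla\phi)\det\bar P.
\end{align*}
Positivity of the index form gives $S:=P+\bar P>0$. Differentiation gives $dX=(d\exp)P$ and $d\bar X=(d\exp)\bar P$, so $A$ and $\bar A$ are the pull-backs of $f$ and $\bar f$. Both have integral one, because $X$ and $\bar X$ are homotopic to the identity.

Perturbing $\phi$ by $w$ has the same first order effect on $X$ as displacing $z$ by $-P^{-1}\nabla w$. The linearizations of $A$ and $\bar A$ are therefore
\begin{equation}\label{linear}
-\dv(\fa\nabla w)\quad\text{and}\quad\dv(\bar\fa\nabla w),\qquad
\fa=f(X)\,j\cof P,\quad\bar\fa=\bar f(\bar X)\,j\cof\bar P;
\end{equation}
the formulas extend to singular $P,\bar P$ by continuity. We put $Lw=\dv((\fa+\bar\fa)\nabla w)$.

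Away from the cut locus, eliminating the midpoint $z$ from \eqref{triangle} gives
\begin{equation}\label{schur}
c_{xx}(x,z)-\tfrac12c_{xx}(x,\bar x)=c_{xz}S^{-1}c_{zx}>0,\qquad
\tfrac12c_{x\bar x}=-c_{xz}S^{-1}c_{z\bar x}.
\end{equation}
Thus the Kim--McCann metric pulls back under $(X,\bar X)$ to $2PS^{-1}\bar P$, which equals $2(P^{-1}+\bar P^{-1})^{-1}>0$ when $P,\bar P>0$.

\begin{definition}{\bf (Regular and critical pairs)}
A smooth function $\phi$ is an \emph{admissible solution} for $(f,\bar f)$ if the graph of $\nabla\phi$ lies in $\U$, $P\ge0$, $\bar P\ge0$, and $A[\phi]=\bar A[\phi]=:\rho$. The pair is \emph{regular} if it has an admissible solution with $\rho>0$. It is \emph{critical} if it has one for which $\rho$ vanishes at exactly one point $z_0$, with positive definite Hessian there.
\end{definition}

\begin{lemma}{\bf (Admissible solutions are optimal)}\label{L:optimal}
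For a regular or critical pair, $X$ and $\bar X$ are homeomorphisms, $F=\bar X\circ X^{-1}$, and $\Gamma$ is the graph of $F$ and avoids the cut locus. Up to a constant $\phi=\phi^+=\phi^-$, and $\rho$ is the density of the midpoint measure.
\end{lemma}

\begin{proof}
The map $X$ has degree one and nonnegative Jacobian, so each regular value has one preimage. Since $X$ is a local diffeomorphism except at one point, two points with the same image would produce an open set of values with two preimages. So $X$, and likewise $\bar X$, is a homeomorphism.

Define $u(X(z))=2\phi-|\nabla\phi|^2$ and $\bar u(\bar X(z))=-2\phi-|\nabla\phi|^2$. By the first variation formula $u\in C^1$, and $\nabla u(X(z))$ is the initial velocity of the geodesic which runs from $X(z)$ through $z$ to $\bar X(z)$ in unit time. Given $\bar x$, let $x$ minimize $u+c(\cdot,\bar x)$. The semiconcave function $c(\cdot,\bar x)$ is touched from below at $x$ by a $C^1$ function. Hence $x$ is joined to $\bar x$ by a unique minimizing geodesic, with initial velocity $\nabla u(x)$, and $\bar x=\bar X(X^{-1}x)$.

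It follows that $u+\bar u+c\ge0$, with equality exactly on the graph of $\bar X\circ X^{-1}$, and that this graph avoids the cut locus. The map pushes $f$ to $\bar f$ because $A=\bar A$, so $u,\bar u$ are the Kantorovich potentials. The rest follows from \eqref{phipm}.
\end{proof}

For a regular pair $L$ is elliptic and $F$ is a smooth diffeomorphism. By the implicit function theorem, regular pairs form an open set on which $\phi$ depends smoothly on the pair. This set contains the pairs $f=\bar f$.

Now fix a critical pair, with solution $\phi_0$, maps $X_0,\bar X_0$ and density $\rho_0$. Put $x_0=X_0(z_0)$ and $\bar x_0=\bar X_0(z_0)$. The kernel of $P(z_0)$ is one-dimensional, since otherwise $P\ge0$ would force $\det P=O(d(z,z_0)^4)$. The same holds for $\bar P(z_0)$, and the two kernels differ because $S>0$. We may therefore choose coordinates $z=(\zeta,y)$ centered at $z_0$, with $\zeta=(t,s)\in\R^2$ and $y\in\R^{n-2}$, in which
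\begin{equation}\label{normal}
\fa(z_0)=\partial_s\otimes\partial_s,\qquad\bar\fa(z_0)=\partial_t\otimes\partial_t,\qquad
\rho_0=q(\zeta)+|y|^2+O(|z|^3).
\end{equation}
Here $q$ is a positive definite quadratic form, which we identify with its matrix. The direction $\partial_s$ is killed by $dX_0$ and $\partial_t$ by $d\bar X_0$. Together they span a null plane of the kind on which {\bf (A3w)} is tested in \cite{KM}.

\begin{lemma}{\bf (Two membranes)}\label{L:two}
For pairs near the critical one, $\phi^\pm$ are bounded in $C^{1,1}$, and they tend to $\phi_0$ in $C^1$ as the pair converges. The midpoint measure has a density $\rho$, and almost everywhere
\begin{equation}\label{system}
P[\phi^+]\ge0,\quad\bar P[\phi^-]\ge0,\quad A[\phi^+]=\bar A[\phi^-]=\rho,\quad\rho\,(\phi^+-\phi^-)=0.
\end{equation}
Write $X^+=X[\phi^+]$ and $\bar X^-=\bar X[\phi^-]$. The fiber
\begin{equation}\label{fiber}
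(X^+)^{-1}(x)=\{\exp_x(p/2)\mid p\in\partial u(x)\}
\end{equation}
is the set of maximizers in \eqref{invert}, and contains each critical point of $\phi^+-c(x,\cdot)$ at which $c(x,\cdot)$ is smooth. Extreme points of $\partial u(x)$ give points of $Z$, and $\bar X^-$ maps the part of the fiber lying in $Z$ onto $\partial^cu(x)$.
\end{lemma}

\begin{proof}
The potentials converge uniformly. So $\Gamma$ lies in any prescribed neighbourhood of the graph of $\bar X_0\circ X_0^{-1}$, and the minimizers defining $\phi^+(z)$ are uniformly close to $X_0(z)$. In a small fixed chart around $X_0(z)$, the function $\frac12u+c(\cdot,z)$ is then a maximum of functions $c(\cdot,z)-\frac12c(\cdot,\bar x)+\mathrm{const}$ with $\bar x$ near $\bar X_0(z)$. These are uniformly convex by \eqref{schur}. The minimizer is thus unique and Lipschitz in $z$, and it is characterized by the vanishing of a subgradient.

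This gives the $C^{1,1}$ bound, identifies the minimizer as $X^+(z)$, and proves \eqref{fiber}. At a critical point $z$ of $\phi^+-c(x,\cdot)$ we have $X^+(z)=x$. The remaining claims about fibers follow because $\partial u(x)$ is the convex hull of the velocities leading to $\partial^cu(x)$.

Since $c(X^+(z),\cdot)+\mathrm{const}$ touches $\phi^+$ from above at $z$, we have $P[\phi^+]\ge0$. For almost every $x$ the fiber is the single midpoint of $x$ and $F(x)$. By the area formula $A[\phi^+]$ is the density of the midpoint measure, which is carried by $Z$. The statements about $\phi^-$ are symmetric.
\end{proof}

\section{Main Results and Examples}\label{S:results}

Let $(f_\tau,\bar f_\tau)$ be a path which passes through a critical pair at $\tau=0$, and let $A_\tau,\bar A_\tau$ be the corresponding operators. By Lemma \ref{L:estimates} below, the linearized equation
\[
L\phi_1=\partial_\tau|_{\tau=0}\,(A_\tau-\bar A_\tau)[\phi_0]
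\]
has a smooth solution, unique up to a constant. The number
\[
m=-\dv(\fa\nabla\phi_1)(z_0)
\]
is the rate at which the minimum of the midpoint density changes. We call the path \emph{transversal} if $m\ne0$, and orient it so that $m<0$.

For a positive definite $2\times2$ matrix $B$, put
\[
I(B)=\frac1{2\pi}\int_{|\nu|=1}\frac{\nu_1^2\nu_2^2}{(\nu\cdot B\nu)^2}\,d\nu.
\]
The function $2\log I(B)+\tr(qB)$ is strictly convex, since $I$ is an average of log-convex functions. It tends to $+\infty$ as $B$ becomes singular or unbounded. From now on $B$ denotes its unique minimizer. Define
\[
E=\{\zeta\cdot B^{-1}\zeta+|y|^2\le1\},\qquad
\Psi=\frac{(1-\zeta\cdot B^{-1}\zeta-|y|^2)_+^2}{8\,I(B)\sqrt{\det B}}.
\]
Let $J_\tau$ be the set where $u$ is not differentiable, which is the set of essential discontinuities of $F$. Let $\Sigma_\tau\supset J_\tau$ be the set of points near which $u$ is not smooth. Off $\Sigma_\tau$, the map $F$ is a smooth local diffeomorphism. Near $x_0$ and $\bar x_0$ we use any fixed charts centered at these points.

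\begin{theorem}{\bf (Tearing law)}\label{T:tear}
Let a path pass transversally through a critical pair at $\tau=0$, with $m<0$. For small $\tau<0$ the pair is regular. For $\tau>0$ put $\e=\sqrt{-m\tau}$. Then the following hold as $\tau\downarrow0$.
\begin{enumerate}
\item[(i)] \emph{Vacuum.} We have $\phi^+-\phi^-=\e^4\Psi(z/\e)+O(\e^{9/2})$ uniformly on $M$. For each $\eta>0$, eventually
\[
(1-\eta)\e E\subset V\subset(1+\eta)\e E.
\]
\item[(ii)] \emph{Tear.} Both $\e^{-1}J_\tau$ and $\e^{-1}\Sigma_\tau$ converge in Hausdorff distance to the flat $(n-1)$-dimensional ellipsoidal disc $dX_0(E)$. In particular $F$ is smooth outside a ball of radius $O(\e)$ about $x_0$.
\item[(iii)] \emph{Jump.} For $z$ interior to $E$, let $z',z''$ be the ends of the chord of $E$ through $z$ parallel to $\partial_s$, and let $x=X^+(\e z)$. Then $\e^{-1}x\to dX_0z$, and $\e^{-1}\partial^cu(x)$ converges to the two-point set $\{d\bar X_0z',d\bar X_0z''\}$, locally uniformly in $z$. So the jump of $F$ at $x$ has length
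\[
2\e\,|d\bar X_0\partial_s|\,\sqrt{\frac{\det B}{B_{11}}}\;\sqrt{1-\frac{t^2}{B_{11}}-|y|^2}\;+\;o(\e).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}{\bf (Stability and existence)}\label{T:stable}
\begin{enumerate}
\item[(i)] Let a path on $[-\tau_0,\tau_0]$ be regular for $\tau<0$ and pass transversally through a critical pair at $\tau=0$. Then each sufficiently close path is regular up to a time near $0$, at which it passes transversally through a critical pair.
\item[(ii)] If some tangent plane of $M$ has negative sectional curvature, then critical pairs exist. Every critical pair lies on a transversal path.
\end{enumerate}
\end{theorem}

Following \cite{LV}, call $M$ \emph{nonfocal} if no minimizing geodesic has conjugate endpoints.

\begin{theorem}{\bf (Genericity on surfaces)}\label{T:generic}
Let $M$ be a nonfocal closed surface. Among the paths on $[0,1]$ which start at a regular pair, an open dense set consists of paths of two kinds: those which remain regular, and those which first cease to be regular at a time $\tau_*<1$, by passing transversally through a critical pair.
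\end{theorem}

\begin{example}[Hyperbolic surfaces]
Every surface of nonpositive curvature is nonfocal. On a closed hyperbolic surface, join a pair $f=\bar f$ by a generic path to a pair with nonempty vacuum. The optimal map is a diffeomorphism until a time $\tau_*$. At $\tau_*$ it is a homeomorphism, smooth except at one point. Just afterwards it has a tear whose length and width are both of order $\sqrt{\tau-\tau_*}$.
\end{example}

\begin{example}[The isotropic case]
If $q=|\zeta|^2$, then $B=2I$ and $\Psi=2(1-\frac12|\zeta|^2-|y|^2)_+^2$. A smooth continuation of the solution would have negative density approximately on the ball $|z|<\e$. The true vacuum is wider by a factor $\sqrt2$ in the two null directions, and has the same width in the others.
\end{example}

\section{Proof of Main Results}\label{S:proofs}

At a critical pair $L$ degenerates at $z_0$, where only the directions $\partial_t$ and $\partial_s$ diffuse. We first show that no derivatives are lost there, by the Bernstein--Oleinik method.

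\begin{lemma}{\bf (Estimates across the degenerate point)}\label{L:estimates}
There is $\delta>0$ with the following property. Let $(f,\bar f)$ range over a bounded subset of $C^\infty$ within $C^2$-distance $\delta$ of the critical pair, and let $\phi$ be an admissible solution with $\|\phi-\phi_0\|_{C^4}\le\delta$. Then, uniformly in these data and in $0\le\nu\le1$,
\[
\|\phi\|_{C^k}\le C_k,\qquad
\|w\|_{C^k}\le C_k\big(\|(L+\nu\Delta)w\|_{C^{k+1}}+\|w\|_{C^0}\big).
\]
For smooth $h$ of mean zero, $Lw=h$ has a unique smooth solution of mean zero. It depends continuously on $(f,\bar f,\phi,h)$.
\end{lemma}

\begin{proof}
The density $\rho\ge0$ is $C^2$-close to $\rho_0$. So $\rho\ge d(\cdot,z_*)^2/C$, where $z_*$ is its minimum point. For each $r>0$ the equation is thus uniformly elliptic outside $B_{r/2}(z_*)$, and Schauder theory bounds all derivatives outside $B_r(z_*)$.

Inside, argue by induction on $k\ge5$. Put $a=\fa+\bar\fa\ge0$, which is bounded in $C^2$. Differentiating the equation gives, for $|\alpha|=k$,
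\[
a^{ij}\partial^\alpha\phi_{ij}+b^i\partial^\alpha\phi_i
=-\sum_l\alpha_l(\partial_la^{ij})\,\partial^{\alpha-e_l}\phi_{ij}+O(1+|D^k\phi|),
\]
with $b$ bounded. Oleinik's inequality \cite[Lemma 1.7.1]{OR} states that a nonnegative matrix function with bounded second derivatives satisfies $(\partial_la^{ij}v_{ij})^2\le Ca^{ij}v_{ih}v_{jh}$ for symmetric $v$. Hence $N=\sum_{|\alpha|=k}(\partial^\alpha\phi)^2$ obeys
\[
a^{ij}N_{ij}+b^iN_i+CN\ge-C.
\]
Since $a^{ss}\ge1/2$ near $z_*$, for small $r$ this operator takes the positive function $2-(s-s_*)^2/r^2$ to values below $-1$ on $B_r(z_*)$. The maximum principle bounds $N$ there in terms of its boundary values. The linear estimate is proved in the same way, starting from $k=1$.

Smooth solutions of $Lw=0$ are constant, because $a>0$ except at one point. By compactness, the term $\|w\|_{C^0}$ can be dropped when $w$ has mean zero and $k\ge3$. Solving $(L+\nu\Delta)w=h$ and letting $\nu\downarrow0$ gives existence. The uniform estimate and uniqueness give continuity.
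\end{proof}

Given a path through the critical pair, we can now solve successively for the Taylor coefficients in $\tau$ of a solution; each right-hand side has mean zero because $\int(A-\bar A)=0$. Borel's lemma yields a smooth family $\tilde\phi_\tau=\phi_0+\tau\phi_1+\cdots$ such that, in every $C^k$ norm,
\begin{equation}\label{formal}
A_\tau[\tilde\phi_\tau]-\bar A_\tau[\tilde\phi_\tau]=O(\tau^\infty).
\end{equation}
Its density is
\begin{equation}\label{formalrho}
\tilde\rho_\tau:=A_\tau[\tilde\phi_\tau]=q(\zeta)+|y|^2+m\tau+O(|z|^3+|\tau||z|+\tau^2).
\end{equation}
When $m\tau<0$ this is negative near $z_0$, so $\tilde\phi_\tau$ must be corrected. The next lemma solves the blow-up of \eqref{system} which governs the correction. Put $r=|\zeta|$.

\begin{lemma}{\bf (The model vacuum)}\label{L:model}
There are $W^\pm\in C^{1,1}(\R^n)$, vanishing for $|y|\ge1$, such that
\[
W^+-W^-=\Psi,\qquad-W^+_{ss}=W^-_{tt}=:\beta,
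\]
and $\rho^\infty:=q(\zeta)+|y|^2-1+\beta$ vanishes a.e.\ on $E$. Outside any neighbourhood of $E$, $\rho^\infty$ is comparable to $|z|^2$, and $W^\pm$ are $C^{2,1}$ with bounded third derivatives. Moreover $W=W^\pm$ satisfies
\begin{equation}\label{decay}
|W|+|DW|+|D^2W|\le\frac{C}{(1+r)^2},\qquad
|D_\zeta W|+|D_\zeta DW|\le\frac C{(1+r)^3},\qquad|D_\zeta^2W|\le\frac C{(1+r)^4}.
\end{equation}
\end{lemma}

\begin{proof}
First let $n=2$, and let $\langle\cdot\rangle$ denote the average over unit vectors $\theta$. Put
\[
h(a)=1-4a^2+\tfrac83a^4-\tfrac83|a|(a^2-1)_+^{3/2}.
\]
Then $\langle h(\varrho\theta_1)\rangle=(1-\varrho^2)_+^2$. Indeed the polynomial part averages to $(1-\varrho^2)^2$, and the substitution $\sigma=\varrho\theta_2$ shows that the last term averages to $-(\varrho^2-1)_+^2$.

The function $h$ is $C^1$ and decays at infinity with its derivatives. Also $h''=-8+32a^2-k(a)$, where $k=0$ for $|a|<1$ and $k>0$ for $|a|>1$. The singularity of $k$ is of order $(a^2-1)^{-1/2}$, so $\langle|h''(\varrho\theta_1)|\rangle$ is bounded in $\varrho$.

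With $\omega=B^{-1/2}\theta$ and $C_B=1/(8I(B)\sqrt{\det B})$, set
\[
W^+=C_B\Big\langle\frac{\omega_1^2}{|\omega|^2}h(\zeta\cdot\omega)\Big\rangle,\qquad
W^-=-C_B\Big\langle\frac{\omega_2^2}{|\omega|^2}h(\zeta\cdot\omega)\Big\rangle.
\]
These functions are $C^{1,1}$ and differ by $\Psi$. Writing $\ell=\omega_1^2\omega_2^2/|\omega|^2$, we have
\[
-W^+_{ss}=W^-_{tt}=C_B\big\langle\ell\,[\,8-32(\zeta\cdot\omega)^2+k(\zeta\cdot\omega)\,]\big\rangle.
\]
A change of variables gives $\langle\ell\rangle=\sqrt{\det B}\,I(B)$ and $\langle\ell\,\omega\otimes\omega\rangle=-\frac12\sqrt{\det B}\,\nabla I(B)$. The minimality of $B$ says $q=-2\nabla I/I$. Therefore
\[
\beta=1-q(\zeta)+C_B\langle\ell\,k(\zeta\cdot\omega)\rangle,
\]
so $\rho^\infty$ vanishes inside $E$ and is positive outside.

Since $\Delta W^+=\Psi_{tt}$ and $W^+$ decays, $W^+$ is $\partial_t^2$ of the logarithmic potential of the even function $\Psi$. Similarly $W^-$ is $-\partial_s^2$ of that potential. Both are smooth outside $E$, and near infinity they are convergent sums of homogeneous terms of degrees $-2,-4,\dots$.

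For general $n$, put $\mu=1-|y|^2$. Take $\mu^2W^\pm(\zeta/\sqrt\mu)$ where $\mu>0$, and zero elsewhere. The identities hold slice by slice. By homogeneity and the decay of the planar functions, the result is $C^{1,1}$. For $r^2\ge C\mu$ it equals $\mu_+^3$ times a smooth function of $(\zeta,\mu)$ with leading term of degree $-2$ in $\zeta$. This gives the remaining claims.
\end{proof}

\begin{lemma}{\bf (Comparison)}\label{L:compare}
Let $D$ be a closed coordinate ball. Let $\Phi^+\ge\Phi^-$ be $C^{1,1}$ functions on $D$ whose gradient graphs lie in $\U$. Suppose that for some $\delta>0$, almost everywhere,
\[
P[\Phi^+]\ge\delta I,\qquad A[\Phi^+]\ge\bar A[\Phi^-]+\delta,\qquad
\bar A[\Phi^-]\le-\delta\ \text{ on }\{\Phi^+>\Phi^-\}.
\]
If $\phi^\pm$ are as in Lemma \ref{L:two}, then $\Theta=\max\{\phi^+-\Phi^+,\phi^--\Phi^-\}$ attains its maximum over $D$ on $\partial D$.
\end{lemma}

\begin{proof}
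Suppose not. Since $\Theta$ is semiconvex, Jensen's lemma \cite[Lemma A.3]{CIL} gives points, outside any prescribed null set, at which $D^2\Theta\le0$ and $D\Theta=o(1)$. At such a point call the sign $\pm$ \emph{active} if $\phi^\pm-\Phi^\pm=\Theta$.

If $+$ is active, then $P[\phi^+]\ge P[\Phi^+]-o(1)$, so $\rho\ge A[\Phi^+]-o(1)>0$. By \eqref{system} we get $\phi^+=\phi^-$. Since $\Phi^+\ge\Phi^-$, the sign $-$ is active too.

If $-$ is active, then $0\le\bar P[\phi^-]\le\bar P[\Phi^-]+o(1)$, so $0\le\rho\le\bar A[\Phi^-]+o(1)$. The last hypothesis forces $\Phi^+=\Phi^-$. Since $\phi^+\ge\phi^-$, the sign $+$ is active too.

So both signs are active, and $A[\Phi^+]\le\bar A[\Phi^-]+o(1)$. This is a contradiction.
\end{proof}

We also need a criterion for smoothness where the midpoint density has size $\kappa^2$, with constants independent of $\kappa$. It is proved in Appendix \ref{A:reg}.

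\begin{proposition}{\bf (Regularity near a vacuum)}\label{P:reg}
Given $C_0$ there is $\eta_0>0$ such that the following holds for all pairs close to the critical one. Let $0<\kappa\le1$, and let $\Phi$ be defined on $B_{\kappa/C_0}(z_1)$ and satisfy there:
\begin{enumerate}
\item[(a)] $\|\Phi\|_{C^{2,1}}\le C_0$, and $P[\Phi],\bar P[\Phi]$ are positive definite, each with second smallest eigenvalue at least $1/C_0$;
\item[(b)] $A[\Phi]$ and $\bar A[\Phi]$ take values in $[\kappa^2/C_0,C_0\kappa^2]$, have Lipschitz constants at most $C_0\kappa$, and differ by at most $\eta_0\kappa^2$;
\item[(c)] $|\phi^\pm-\Phi|\le\eta_0\kappa^4$.
\end{enumerate}
Then $u$ is smooth near $X^+(z_1)$. Consequently $Z$ contains a neighbourhood of $z_1$.
\end{proposition}

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\tau>0$ and $\e^2=-m\tau$, set
\[
w^\pm(z)=\e^4W^\pm(z/\e)\,\chi(r/\sqrt\e).
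\]

\begin{proposition}{\bf (Expansion of the potentials)}\label{P:expand}
With a suitable normalization of the potentials, $\phi^\pm=\tilde\phi_\tau+w^\pm+O(\e^{9/2})$ uniformly on $M$.
\end{proposition}

\begin{proof}
Work in a ball $D=\{|z|\le r_0\}$, with $r_0$ small and independent of $\e$.

\emph{Step 1: the corrected functions.} At $\tau=0$ the matrices $\fa,\bar\fa$ are nonnegative and their $yy$-blocks vanish at $z_0$, so these blocks are $O(|z|^2)$. For $w$ small in $C^{1,1}$, \eqref{linear}, \eqref{normal} and \eqref{formal} therefore give
\begin{gather}
A_\tau[\tilde\phi_\tau+w]=\tilde\rho_\tau-w_{ss}+O(\mathcal E),\qquad
\bar A_\tau[\tilde\phi_\tau+w]=\tilde\rho_\tau+w_{tt}+O(\mathcal E+\e^6),\label{taylor}\\
\mathcal E=(|z|+\e^2)|D_\zeta Dw|+(|z|^2+\e^2)|D^2w|+|Dw|+|D^2w|^2.\notag
\end{gather}
Put $\lambda=1+r/\e$. On the support of $w^\pm$ we have $|z|\le C\e\lambda$ and $\lambda\le C\e^{-1/2}$. By \eqref{decay}, for $w=w^\pm$ both $\mathcal E$ and the errors due to the cutoff are $O(\e^3\lambda^{-2})$. Hence on $D$ both $A_\tau[\tilde\phi_\tau+w^+]$ and $\bar A_\tau[\tilde\phi_\tau+w^-]$ equal
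\begin{equation}\label{approx}
\tilde\rho_\tau+\e^2\beta(z/\e)+O(\e^3\lambda^{-2}).
\end{equation}
By \eqref{formalrho}, this is
\begin{equation}\label{approx2}
\e^2\rho^\infty(z/\e)+O(|z|^3+\e^3).
\end{equation}

\emph{Step 2: barriers.} Fix $R$ with $E\subset\{|z|\le R/2\}$. For a large constant $N$, put
\[
b=N\e^{9/2}(R^2\e^2+r^2)^{1/4},\qquad\Phi^\pm=\tilde\phi_\tau+w^\pm-b.
\]
Direct computation shows that $b_{tt}+b_{ss}\ge N\e^3\lambda^{-3/2}/C$ everywhere, and that $b_{tt}$ and $b_{ss}$ are each at least $N\e^3/C$ where $r\le R\e$. The extra contribution of $b$ to $\mathcal E$ is at most $C(r_0+N\e)N\e^3\lambda^{-3/2}$. Choose $r_0$ small, then $N$ large, then $\e$ small. We check the hypotheses of Lemma \ref{L:compare}.

By \eqref{taylor} and \eqref{approx},
\[
A_\tau[\Phi^+]-\bar A_\tau[\Phi^-]\ge N\e^3\lambda^{-3/2}/C-C\e^3\lambda^{-2}>0.
\]
On $\{|z|\le R\e\}$, \eqref{approx2} and $\rho^\infty\ge0$ give $A_\tau[\Phi^+]\ge N\e^3/C-C\e^3>0$. On the rest of $D$ they give $A_\tau[\Phi^+]\ge|z|^2/C-C|z|^3-CN\e^3>0$. Since $n-1$ eigenvalues of $P[\Phi^+]$ are close to the positive eigenvalues of $P[\phi_0](z_0)$, it follows that $P[\Phi^+]>0$. Finally $\{\Phi^+>\Phi^-\}$ is the interior of $\e E$, where $\rho^\infty(z/\e)=0$ and so $\bar A_\tau[\Phi^-]\le C\e^3-N\e^3/C<0$. For fixed $\e$, all these inequalities hold with a uniform margin.

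Apply Lemma \ref{L:compare}, and then its symmetric counterpart with $+b$ in place of $-b$. Since $w^\pm=0$ on $\partial D$, we obtain on $D$
\begin{equation}\label{inner}
\min_{\partial D}(\phi^--\tilde\phi_\tau)-C\e^{9/2}\le\phi^\pm-\tilde\phi_\tau-w^\pm\le\max_{\partial D}(\phi^+-\tilde\phi_\tau)+C\e^{9/2}.
\end{equation}

\emph{Step 3: the exterior.} Let $\Omega=M\setminus\{|z|\le r_0/2\}$, a connected set on which $w^\pm=0$. For small $\tau$, Proposition \ref{P:reg} applies at each point of $\Omega$, with $\kappa=1$ and $\Phi=\tilde\phi_\tau$. So $\phi^+=\phi^-$ on $\Omega$.

There $h=\phi^+-\tilde\phi_\tau$ solves a linear equation $a^{ij}h_{ij}+b^ih_i=O(\tau^\infty)$ with bounded coefficients. It is uniformly elliptic, because $P,\bar P$ are nonnegative at $\phi^+$ and uniformly positive at $\tilde\phi_\tau$. Let $\Omega'$ be the closure of $M\setminus D$, a compact subset of $\Omega$. The Krylov--Safonov Harnack inequality \cite[Chapter 9]{GT} gives $\vartheta<1$, independent of $\tau$, with
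\[
\osc_{\Omega'}h\le\vartheta\osc_\Omega h+O(\tau^\infty).
\]
On the other hand \eqref{inner} gives $\osc_\Omega h\le\osc_{\Omega'}h+C\e^{9/2}$. Thus $\osc_\Omega h\le C\e^{9/2}$. Together with \eqref{inner}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tear}]
Let $\tau<0$ be small. By \eqref{formal} and \eqref{formalrho}, $P[\tilde\phi_\tau]$ and $\bar P[\tilde\phi_\tau]$ are at least $|\tau|/C$. Energy estimates show that the linearized operator at $\tilde\phi_\tau$ has an inverse $H^k\to H^{k+2}$, on functions of mean zero, with norm at most $C|\tau|^{-k-2}$. The residual is $O(\tau^\infty)$. For each large $k$, the contraction mapping principle therefore gives an exact solution
\begin{equation}\label{regside}
\phi_\tau=\tilde\phi_\tau+O(\tau^\infty)\quad\text{in }H^{k+2}.
\end{equation}
It has $P,\bar P>0$ and is smooth by ellipticity, so the pair is regular.

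Now let $\tau>0$ and fix $\eta>0$. Since $w^+-w^-=\e^4\Psi(z/\e)$, Proposition \ref{P:expand} gives the expansion in (i) and the inclusion $(1-\eta)\e E\subset V$.

Let $z_1\in D$ lie outside $(1+\eta)\e E$. Take $\kappa=\e+|z_1|$ and $\Phi=\tilde\phi_\tau+w^+$. For $C_0$ large depending on $\eta$, the ball $B_{\kappa/C_0}(z_1)$ misses $(1+\eta/2)\e E$. On this ball $w^+=w^-$ and $\|w^+\|_{C^{2,1}}\le C\e$. So \eqref{formalrho} and \eqref{approx}--\eqref{approx2} give hypotheses (a) and (b) of Proposition \ref{P:reg}. Hypothesis (c) holds because $\e^{9/2}=o(\kappa^4)$. Points outside $D$ were treated in Step 3 above. We conclude that
\begin{equation}\label{localize}
X^+(z_1)\notin\Sigma_\tau\quad\text{and}\quad z_1\in Z\qquad\text{for all }z_1\notin(1+\eta)\e E.
\end{equation}
This completes (i).

If $u$ is differentiable at $x$, the fiber \eqref{fiber} is a single point of $Z$. As $X^+$ is onto, it follows that
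\[
X^+((1-\eta)\e E)\subset J_\tau\subset\Sigma_\tau\subset X^+((1+\eta)\e E).
\]
Interpolating between $\phi^\pm-\tilde\phi_\tau=O(\e^4)$ and the $C^{1,1}$ bounds gives $\nabla\phi^\pm=\nabla\phi_0+O(\e^2)$. Hence
\begin{equation}\label{linearmaps}
X^+(z)=dX_0z+O(\e^2),\qquad\bar X^-(z)=d\bar X_0z+O(\e^2)\qquad\text{for }|z|\le C\e.
\end{equation}
This proves (ii).

Let $x=X^+(\e z)$ with $z$ interior to $E$. Then $x\in\Sigma_\tau$, so by \eqref{localize} the whole fiber over $x$ lies in $(1+\eta)\e E$. By \eqref{linearmaps} it lies within $O(\e^2)$ of the line $\e z+\R\partial_s$. Its points in $Z$ lie outside $(1-\eta)\e E$. Since $\eta$ is arbitrary, they are within $o(\e)$ of $\e z'$ or $\e z''$.

The convex set $\partial u(x)$ has diameter $O(\e)$, and on it $p\mapsto\exp_x(p/2)$ is affine up to $O(\e^2)$. Its extreme points give points of $Z$. So $\e z$ is within $O(\e^2)$ of the convex hull of the points of the fiber in $Z$, and both ends of the chord must occur. Applying $\bar X^-$ and \eqref{linearmaps} proves (iii).
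\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stable}(i)]
Let paths $\pi_j$ converge to the given path $\pi$, and let $\tau_j$ be the first time at which $\pi_j$ is not regular. Openness of the regular set gives $\liminf\tau_j\ge0$. For small $\tau>0$ the pair $\pi(\tau)$ has $\phi^+\ne\phi^-$, which is also an open condition. So $\tau_j$ exists for large $j$, and $\tau_j\to0$.

Take $\delta$ and $C_5$ from Lemma \ref{L:estimates}, and normalize all solutions to have mean zero. Fix $\tau_1<0$ close to $0$. By \eqref{regside} and the implicit function theorem, for large $j$ the solution for $\pi_j(\tau_1)$ is within $\delta/2$ of $\phi_0$ in $C^4$.

For $\tau\in[\tau_1,\tau_j)$ the solution $\phi$ is as close to $\phi_0$ in $C^0$ as we please, provided $\tau_1$ is close to $0$ and $j$ is large. As long as $\|\phi-\phi_0\|_{C^4}\le\delta$, the $C^5$ bound and interpolation improve this to $\delta/2$. By continuity the bound persists up to $\tau_j$.

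Lemma \ref{L:estimates} now provides a smooth admissible limit at $\tau_j$, and these limits tend to $\phi_0$ in $C^\infty$. The density of the limit must vanish somewhere, and it is $C^2$-close to $\rho_0$. So $\pi_j(\tau_j)$ is critical. By the last assertion of Lemma \ref{L:estimates}, the rates $m_j$ tend to $m\ne0$.
\end{proof}

\section{Perspective and conclusions}\label{S:persp}

Kim and McCann showed that the curvature of null planes decides whether optimal maps can be discontinuous. The results above show how these planes take part in the event. While the pair is regular, the graph of $F$ is spacelike. At the critical moment it becomes tangent to one null plane, and a hole then opens in the graph. Seen from the source, the hole is collapsed along $\partial_s$ and becomes a tear of $F$. Seen from the target, it is collapsed along $\partial_t$ and becomes a tear of $F^{-1}$. By Theorems \ref{T:tear} and \ref{T:stable}(ii) together with \cite{OAI2}, a manifold satisfying {\bf (A3w)} has no critical pairs.

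The blow-up of \eqref{system} is an obstacle problem for two membranes, one made of strings in the $s$ direction and the other of strings in the $t$ direction. The metric and the densities enter it only through the quadratic form $q$, which explains why the law is universal.

We do not prove that the tear is a smooth hypersurface at fixed $\tau>0$; Theorem \ref{T:tear} determines it only to leading order. Genericity is proved only for nonfocal surfaces, because in higher dimensions we lack an a priori $C^3$ estimate for admissible solutions. Nor do we settle whether the singular set has dimension at most $n-1$ for all smooth data, as it does for the Euclidean cost and smooth targets \cite{CLLLW}. In view of Lemma \ref{L:model}, that question appears to require an understanding of all free boundaries of the string problem, and not only the elliptical ones.

\appendix

\section{Regularity on eccentric sections}\label{A:reg}

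We use the following consequence of \cite[Theorems 4.3 and 5.3]{DPF}.

\begin{theorem}{\bf (De Philippis--Figalli)}\label{T:DPF}
There is $\delta_n>0$ with the following property. Let $\mathcal C,\bar{\mathcal C}\subset\R^n$ be closed sets containing $B_{1/3}$ and contained in $B_3$. Let $c,f,\bar f$ be smooth. Let $u$ be $c$-convex, with $\partial^cu(\mathcal C)\subset B_3$, and suppose its transport map pushes $f1_{\mathcal C}$ to $\bar f1_{\bar{\mathcal C}}$. If, on $B_3$,
\[
\|f-1\|_{C^1}+\|\bar f-1\|_{C^1}+\|c+x\cdot\bar x\|_{C^3}+\|u-\tfrac12|x|^2\|_{C^0}\le\delta_n,
\]
then $u\in C^{2,\alpha}(B_{1/9})$ for some $\alpha>0$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{P:reg}]
We choose a small $\theta>0$, and then $\eta_0$ much smaller than $\theta^4$. Write $X,\bar X$ for the maps associated with $\Phi$. By (c) and interpolation, $|\nabla\phi^\pm-\nabla\Phi|\le C\sqrt{\eta_0}\,\kappa^2$ on the ball of half the radius. In particular $(X,\bar X)$ stays away from the cut locus there.

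\emph{Step 1: a base point.} Let $x_1=X^+(z_1)$. The function $c(x_1,\cdot)+\frac12u(x_1)-\Phi$ is at least $-\eta_0\kappa^4$, and is at most $\eta_0\kappa^4$ at $z_1$. Add $\kappa^2|z-z_1|^2$ and take a minimum point $z_2$. Then $|z_2-z_1|\le\sqrt{2\eta_0}\,\kappa$, and the vanishing of the gradient gives
\begin{equation}\label{base}
d(x_1,X(z_2))\le C\sqrt{\eta_0}\,\kappa^3.
\end{equation}

\emph{Step 2: coordinates.} Put $x_2=X(z_2)$ and $\bar x_2=\bar X(z_2)$. Use coordinates $\xi,\bar\xi$ centered at these points which are affine functions of $D_{\bar x}c(x,\bar x_2)$ and $D_xc(x_2,\bar x)$. They can be normalized so that
\[
c(x,\bar x)-c(x,\bar x_2)-c(x_2,\bar x)+c(x_2,\bar x_2)=-\xi\cdot\bar\xi+e(\xi,\bar\xi),
\]
where $e=\sum\xi_i\xi_j\bar\xi_k\bar\xi_l\,e_{ijkl}$ with smooth bounded coefficients.

Let $\Gamma_\Phi$ be the image of $(X,\bar X)$, a $C^{1,1}$ submanifold which $z$ parameterizes with bounded distortion. On it the functions
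\[
U=2\Phi-2c(X,z),\qquad\bar U=-2\Phi-2c(z,\bar X)
\]
satisfy $dU=-D_xc\,dX$ and $d\bar U=-D_{\bar x}c\,d\bar X$. So $\Gamma_\Phi$ is Lagrangian for the form $c_{i\bar j}d\xi_i\wedge d\bar\xi_j$. It is spacelike by \eqref{schur}. After a rotation, its tangent plane at $z_2$ is therefore $\bar\xi_i=\mu_i\xi_i$ with $\mu_i>0$. Comparing singular values with those of $P$ and $\bar P$, we may arrange
\[
\mu_1\asymp\kappa^2,\qquad\mu_n\asymp\kappa^{-2},\qquad\mu_i\asymp1\quad(1<i<n).
\]
Then $v=(\xi_1,\dots,\xi_{n-1},\bar\xi_n)$ is a uniformly $C^{1,1}$ chart of $\Gamma_\Phi$ on $|v|\le\kappa/C$.

We claim that the second derivatives of $\bar\xi_1$ and $\xi_n$ in the variables $v_1,v_n$ are $O(\kappa)$. This follows from three observations.
\begin{itemize}
\item The function $\partial_n\xi_n=\det(\partial\xi/\partial v)$ is $A[\Phi]$ times a Lipschitz factor. By (b) it has Lipschitz constant $O(\kappa)$.
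\item Likewise $\det(\partial_j\bar\xi_i)_{i,j<n}$ is $\bar A[\Phi]$ times a Lipschitz factor. Its middle block is uniformly invertible, and its off-diagonal entries are Lipschitz and $O(\kappa)$. Taking a Schur complement shows that $\partial_1\bar\xi_1$ has Lipschitz constant $O(\kappa)$.
\item The Lagrangian condition on $\partial_1,\partial_n$ expresses $\partial_n\bar\xi_1+\partial_1\xi_n$ as a sum of mixed second derivatives of $e$ times Lipschitz factors. So this function too has Lipschitz constant $O(\kappa)$.
\end{itemize}
The first two observations bound all the derivatives in the claim except $\partial_1^2\xi_n$ and $\partial_n^2\bar\xi_1$, and the third then bounds these.

Rescale by
\[
h=\theta^2\kappa^4,\qquad\xi_i=\sqrt{h/\mu_i}\;\hat x_i,\qquad\bar\xi_i=\sqrt{h\mu_i}\;\hat y_i,\qquad
\hat v=(\hat x_1,\dots,\hat x_{n-1},\hat y_n).
\]
Let $\Omega$ be the set of $z$ with $|\hat v|\le6$. On $\Omega$ we have $|v_1|,|v_n|\le C\theta\kappa$ and $|v_i|\le C\theta\kappa^2$ for the other indices. The units for $\bar\xi_1$ and $\xi_n$ are of size $\theta\kappa^3$. By the claim and Taylor's formula,
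\[
\hat x=\hat v+O(\theta),\qquad\hat y=\hat v+O(\theta)\qquad\text{in }C^1(\{|\hat v|\le6\}).
\]
The rescaled cost $\hat c=-\hat x\cdot\hat y+e/h$ is within $O(\theta^2)$ of $-\hat x\cdot\hat y$ in $C^3(B_7\times B_7)$. Normalize $u$ and $\bar u$ accordingly: for instance
\[
\hat u=\big(u+c(\cdot,\bar x_2)-U(z_2)-c(x_2,\bar x_2)\big)/h.
\]
Under the same normalization, integrating their differentials shows that $U$ and $\bar U$ both become $\frac12|\hat v|^2+O(\theta)$.

\emph{Step 3: the true potentials.} Let $x$ have $|\hat x|\le4$. By \eqref{triangle},
\[
2\Phi(z)-2c(x,z)\le-c(x,\bar X(z))-\bar U(z),
\]
with equality when $X(z)=x$. After normalization the right side is $\frac12|\hat x|^2-\frac12|\hat x-\hat v|^2+O(\theta)$. Replacing $\Phi$ by $\phi^+$ costs at most $2\eta_0/\theta^2\le\theta$. So the maximum of $\phi^+-c(x,\cdot)$ over $\Omega$ is attained in the interior and not on $\partial\Omega$. By Lemma \ref{L:two} it is the global maximum, and \eqref{invert} gives
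\[
\hat u=\tfrac12|\hat x|^2+O(\theta)\qquad\text{on }B_4.
\]

The fiber over $x$ is connected, so it lies in $\Omega$. Each $\bar x\in\partial^cu(x)$ is thus within $C\sqrt{\eta_0}\,\kappa^2$ of $\bar X(\Omega)$, and has $|\bar\xi|\le C\theta\kappa$. For such $\bar x$ we have $e/h=O(\theta^2)$ on $B_4$. The support inequality for $\hat u$ then gives $|\hat y-\hat x|\le C\sqrt\theta$ whenever $|\hat x|\le3$. The same holds with the roles of $x$ and $\bar x$ exchanged.

\emph{Step 4: conclusion.} Take $\mathcal C=\{|\hat x|\le1\}$ and $\bar{\mathcal C}=\partial^c\hat u(\mathcal C)$. By Step 3, $B_{1/3}\subset\bar{\mathcal C}\subset B_3$. The rescaled densities are constants times $1+O(\theta)$ in $C^1$. The ratio of the two constants is $A[\Phi]/\bar A[\Phi]$ at $z_2$, which is $1+O(\eta_0)$.

Theorem \ref{T:DPF} therefore applies, and $\hat u\in C^{2,\alpha}(B_{1/9})$. Its Monge--Amp\`ere equation is then locally uniformly elliptic, so $\hat u$ is smooth there. By \eqref{base}, $|\hat x_1|\le C\sqrt{\eta_0}/\theta<1/9$.
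\end{proof}

\section{Critical pairs from negative curvature}\label{A:exist}

\begin{proof}[Proof of Theorem \ref{T:stable}(ii)]
Take normal coordinates $(t,s,y)$ at a point where $\partial_t\wedge\partial_s$ has sectional curvature $K<0$. In Steps 1--3, $A$ and $\bar A$ are computed with unit densities.

\emph{Step 1: a germ.} Let $G_0=\frac12(s^2-t^2)$, and consider $G_0+\phi_4$ with $\phi_4$ a quartic form. At the origin $P=\diag(2,0,1,\dots,1)$ and $\bar P=\diag(0,2,1,\dots,1)$. Up to $O(|z|^3)$,
\[
A=2P_{ss}=2(q_1-\partial_s^2\phi_4),\qquad\bar A=2\bar P_{tt}=2(q_2+\partial_t^2\phi_4),
\]
with quadratic forms $q_1,q_2$ independent of $\phi_4$.

On the $t$-axis, to leading order,
\[
g_{ss}=1-\tfrac13Kt^2,\qquad H_{ss}=g_{ss}-\tfrac13Kt^2,\qquad\Gamma^t_{ss}=\tfrac23Kt.
\]
So the coefficient of $t^2$ in $q_1$ is $k:=-\frac43K>0$. Similarly the coefficient of $s^2$ in $q_2$ is $k$. Let $\phi_4$ be the sum of the double primitive in $s$ of $q_1-k|z|^2$ and the double primitive in $t$ of $k|z|^2-q_2$, both taken from $0$. The first summand is affine in $t$ and the second is affine in $s$. Hence $A$ and $\bar A$ both equal $2k|z|^2+O(|z|^3)$.

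Adding a form $\phi_l$ of degree $l\ge5$ changes $A-\bar A$ by $-2(\partial_t^2+\partial_s^2)\phi_l+O(|z|^{l-1})$, and $\partial_t^2+\partial_s^2$ is onto on forms. By induction and Borel's lemma there is a smooth germ $\phi^0=G_0+O(|z|^4)$ for which $A-\bar A$ vanishes to infinite order and $A=2k|z|^2+O(|z|^3)$.

\emph{Step 2: a Euclidean cap.} The polynomial
\[
w=t^6-s^6+t^2s^4-s^2t^4+(t^2-s^2)|y|^4
\]
has $w_{tt}\ge|z|^4/C$ and $-w_{ss}\ge|z|^4/C$. So $G=G_0+w$ satisfies $-I<D^2G<I$ in a punctured neighbourhood of $0$.

Define $U$ near $0$ by $\nabla U(z-\nabla G)=z+\nabla G$. This function is convex and $C^1$, and away from $0$ it is smooth with positive definite Hessian. Extend it from a small ball to $\R^n$ by taking a regularized maximum with a steep paraboloid. Then modify the paraboloid radially so that $U=\frac12|x|^2+\mathrm{const}$ near infinity, keeping the Hessian positive definite.

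Reversing the transformation gives $G\in C^\infty(\R^n)$ which equals $G_0+w$ on some ball $B_a$, is constant near infinity, and has $-I<D^2G<I$ away from $0$. We may take $a$ as small as we like.

\emph{Step 3: gluing.} Let $\chi$ equal $1$ on $B_{1/2}$ and be supported in $B_1$. For small $\sigma$, define on $M$
\[
\phi=\sigma^2G(z/\sigma)+\chi\big(z/(a\sigma)\big)(\phi^0-G_0)-\chi(z/\sigma^3)\,\sigma^{-4}w,
\]
extended by a constant. It equals $\phi^0$ near $0$. We check that $P,\bar P>0$ away from $0$.
\begin{itemize}
\item For $|z|\le\sigma^3$, $\phi$ differs from $\phi^0$ by $O(\sigma^2|z|^2)$ in $C^2$. So $A,\bar A\ge k|z|^2$.
\item For $\sigma^3\le|z|\le a\sigma/2$, $\phi=\phi^0+\sigma^{-4}w$. The added term raises $A$ by $-2\sigma^{-4}w_{ss}$ and $\bar A$ by $2\sigma^{-4}w_{tt}$, with relative error $O(|z|+a^4)$. So both remain positive.
\item For $|z|\ge a\sigma/2$, $P$ and $\bar P$ differ from $I\mp D^2G(z/\sigma)$ by $o(1)$ as $\sigma\to0$.
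\end{itemize}
In the first two regions $n-1$ eigenvalues of each matrix are bounded below, so a positive determinant suffices.

\emph{Step 4: densities.} As in Lemma \ref{L:optimal}, $\bar X$ is a homeomorphism. If $g$ is smooth and vanishes to infinite order at $0$, then $(g/\bar A)\circ\bar X^{-1}$ is smooth on $M$. Indeed its derivatives are bounded by those of $g$ times negative powers of $|z|$, so they all tend to zero at $\bar X(0)$. Let $f$ be constant and $\bar f=f\cdot(A/\bar A)\circ\bar X^{-1}$. This is a smooth positive probability density, and $(f,\bar f)$ is critical.

\emph{Step 5: transversal paths.} Take any critical pair, with coordinates \eqref{normal}. On forms of degree $l$, the operator $L$ acts as $\partial_t^2+\partial_s^2$ up to $O(|z|^{l-1})$. So there is a smooth $w=s^2-t^2+O(|z|^3)$ with $Lw$ vanishing to infinite order at $z_0$. Keep $f$ fixed and set
\[
\bar f_\tau=\bar f\cdot\big(1-\tau\,(Lw/\rho_0)\circ\bar X_0^{-1}\big).
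\]
For small $\tau$ this is a path of pairs, by Step 4 and $\int Lw=0$. It has $\phi_1=w$, so $m=-w_{ss}(z_0)=-2$.
\end{proof}

\section{Generic paths on surfaces}\label{A:generic}

Let $M$ be a nonfocal closed surface. The $(z,p)$ whose geodesics are minimizing on $[-1,1]$ form a compact subset of $\U$. In this appendix we consider only admissible solutions of mean zero whose gradient graphs lie in this subset. By Lemma \ref{L:optimal}, these include the solutions for regular pairs.

\begin{lemma}{\bf (Compactness and continuation)}\label{L:compact}
These solutions are bounded in each $C^k$ in terms of the densities. Each belongs to a unique local branch of smooth solutions of $A=\bar A$, depending smoothly on the pair.
\end{lemma}

\begin{proof}
The inequalities $P,\bar P\ge0$ bound $\nabla^2\phi$. In two dimensions the cofactor is linear, so $\fa+\bar\fa\ge(\cof S)/C$ is uniformly elliptic even where $\rho=0$. Each first derivative of $\phi$ thus solves a uniformly elliptic equation with bounded right side. Nirenberg's planar estimate \cite[Theorem 12.4]{GT} bounds $\phi$ in $C^{2,\alpha}$, and Schauder theory bounds the higher norms. The branch comes from the implicit function theorem.
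\end{proof}

\begin{lemma}{\bf (Free variation of the density)}\label{L:runge}
Let $z_1,\dots,z_l$ be distinct zeros of $\rho$ for such a solution. By varying $\bar f$, the first variation $\dot\rho$ of $A[\phi]$ along the branch can be given arbitrary values and differentials at these points.
\end{lemma}

\begin{proof}
Choose a small disc of regular values of $\bar X$. Since $\bar X$ has degree one and nonnegative Jacobian, the preimage $O$ of this disc is mapped onto it diffeomorphically. Every smooth $w$ with $Lw\in C_c^\infty(O)$ is therefore, up to a constant, the variation of $\phi$ induced by some variation of $\bar f$. For it $\dot\rho=-\dv(\fa\nabla w)$.

Let $T$ be a distribution supported at the $z_i$ which annihilates all such $w$. It annihilates constants, so $T=Lv$ for some distribution $v$. Testing with $w$ shows that $v$ is constant on $O$. By unique continuation, $v$ is constant on $M\setminus\{z_1,\dots,z_l\}$. Hence $T$ annihilates every $w$ for which $Lw$ vanishes to infinite order at each $z_i$. By duality, the $3$-jets of arbitrary formal solutions of $Lw=0$ at the $z_i$ are attained simultaneously.

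At $z_i$ both $P$ and $\bar P$ have rank one, so there are coordinates with $\fa=\partial_s\otimes\partial_s$ and $\bar\fa=\partial_t\otimes\partial_t$ at that point. Each harmonic form $h$ in $(t,s)$ is the leading term of a formal solution, and then $\dot\rho$ has leading term $-h_{ss}$. Forms of degrees $2$ and $3$ give all $1$-jets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}]
Openness follows from Theorem \ref{T:stable}(i) and the openness of the regular set.

For density, let $\pi$ be a path starting at a regular pair, extended slightly beyond $[0,1]$. By Lemma \ref{L:compact}, the set of $(\tau,\phi)$ with $\tau\in[0,1]$ and $\phi$ a solution for $\pi(\tau)$ is compact. It is covered by finitely many branches, and these also contain all such solutions for nearby paths.

By Lemma \ref{L:runge} and compactness, there is a finite-dimensional family $\pi_a$ of perturbations such that, on these branches,
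\[
(\tau,z,a)\longmapsto(\rho,d\rho)
\]
is a submersion in $a$ near each zero of $\rho$ belonging to one of these solutions. By Sard's theorem there are arbitrarily small $a$ for which $(\tau,z)\mapsto(\rho,d\rho)$ is transversal to zero near those points. At a zero, its Jacobian determinant is $\partial_\tau\rho\cdot\det\nabla^2\rho$, so both factors are nonzero.

If $\pi_a$ remains regular we are done. Otherwise let $\tau_*$ be the first time at which it is not. By Lemma \ref{L:compact} the solutions converge as $\tau\uparrow\tau_*$, and the limiting density has zeros. They are nondegenerate minima $z_1,\dots,z_l$, each with $\partial_\tau\rho<0$.

Use Lemma \ref{L:runge} to make a further small perturbation with $\dot\rho(z_1)<0$ and $\dot\rho(z_i)=0$ for $i>1$. The minimum near $z_1$ then reaches zero strictly before the others, and strictly before $\tau_*$. At that time the perturbed path leaves the regular set by passing transversally through a critical pair.
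\end{proof}

\end{document}
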